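\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\GL}{GL}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Db}{\mathrm{D}^b}
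\newcommand{\id}{\mathrm{id}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\ctr}{\mathbin{\lrcorner}}

\title[Finite groups of autoequivalences]{Finite groups of autoequivalences of hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective hyperk\"ahler variety with $b_2(X)\geq 4$. We show that a finite group of autoequivalences of $\Db(X)$ which acts trivially on the second Hochschild cohomology embeds into the group of automorphisms of $X$ acting trivially on $\rH^2(X,\ZZ)$. As an application, the finite subgroups of $\Aut\Db(X)$ have bounded order, and for all known deformation types they act faithfully on cohomology and $\Aut\Db(X)$ is virtually torsion free. The proof combines non-algebraic twisted deformations with a connectedness theorem for families of Calabi--Yau categories.
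\end{abstract}

\maketitle

\section{Introduction}

An automorphism of a hyperk\"ahler variety $X$ is almost determined by its action on cohomology. Indeed, the group
\[
\Aut_0(X)=\ker\big(\Aut(X)\to \GL(\rH^2(X,\ZZ))\big)
\]
is finite \cite[Prop.~9.1]{Huy99} and is a deformation invariant \cite[Thm.~2.1]{HT}. This is the starting point for the classification of finite groups of automorphisms by means of lattices.

For the group $\Aut\Db(X)$ of autoequivalences of the derived category the situation is quite different. Its action on cohomology has been studied in depth \cite{Bec,Tae}, but the kernel of this action is large: besides the even shifts, it contains for example the twists along $\mathbb P$-objects \cite{HTh}. As far as we know, there is no hyperk\"ahler variety of dimension greater than $2$ for which this kernel has been determined.

In this paper we settle the question of whether the kernel contains torsion. The answer is that derived categories have no cohomologically invisible symmetries of finite order beyond those accounted for by automorphisms. We state the result in terms of the Hochschild cohomology group $\HH^2(X)$, a vector space of dimension $b_2(X)$ on which $\Aut\Db(X)$ acts by conjugation.

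\begin{theorem}\label{thm:main}
Let $X$ be a projective hyperk\"ahler variety with $b_2(X)\geq 4$, and let $G\subset\Aut\Db(X)$ be a finite subgroup which acts trivially on $\HH^2(X)$. Then there is an injective homomorphism $r\colon G\to\Aut_0(X)$ such that every $\Phi\in G$ acts on $\rH^*(X,\QQ)$ as $r(\Phi)_*$.
\end{theorem}

For K3 surfaces, the kernel of the action on cohomology is the subject of Bridgeland's conjecture \cite{Bri}. Bayer and Bridgeland \cite{BB} computed it in Picard number one, where it is torsion free, and Fan and Lai \cite{FL} classified the finite groups of autoequivalences of such surfaces. Huybrechts \cite{Huy16} described the groups of symplectic autoequivalences which fix a stability condition. These results rest on spaces of stability conditions, on which there is further very recent work in the K3 case \cite{K3a,K3b}. Our main concern is with higher dimensions, and we make no use of stability conditions.

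To state our applications, let $\LL\subset \rH^*(X,\QQ)$ be the image of the topological $K$-theory of $X$ under the Mukai vector. This is a full lattice which is preserved by all autoequivalences (see \cite[\S2]{AT}). For $N\geq 1$, let $\Gamma_X(N)\subset\Aut\Db(X)$ be the kernel of the action on $\LL/N\LL$. It is a normal subgroup of finite index.

\begin{theorem}\label{thm:level}
Let $X$ be a projective hyperk\"ahler variety with $b_2(X)\geq 4$.
\begin{enumerate}
\item The order of every finite subgroup of $\Aut\Db(X)$ divides the integer $\#\Aut_0(X)\cdot\#\GL(\LL/3\LL)$, which depends only on the deformation type of $X$.
\item Suppose that $\Aut(X)$ acts faithfully on $\rH^*(X,\QQ)$. Then $\Gamma_X(N)$ and $\Gamma_X(N)/\ZZ[2]$ are torsion free for all $N\geq 3$. In particular, finite groups of autoequivalences act faithfully on $\rH^*(X,\QQ)$.
\end{enumerate}
\end{theorem}

The hypotheses of (2) hold for every projective hyperk\"ahler variety of known deformation type, whatever its Picard number (Corollary~\ref{cor:known}).

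The proof has two halves. We first deform $X$ to a very general twisted formal hyperk\"ahler manifold, on whose generic fibre every autoequivalence is a shift of an automorphism. The idea of deforming a kernel towards a non-algebraic fibre is due to Huybrechts, Macr\`i and Stellari \cite{HMS09}, as is that of removing rigid objects by a twist \cite{HMS08}, in both cases for K3 surfaces. On its own this says little about $X$, because a non-trivial autoequivalence can be a specialisation of the identity. The second half shows that this cannot happen in finite order. It holds for arbitrary Calabi--Yau categories.

\begin{theorem}\label{thm:CY}
Let $R=\CC[[t]]$ and $K=\CC((t))$. Let $\cC$ be a smooth and proper dg category over $R$ whose relative Serre functor is isomorphic to a shift.
\begin{enumerate}
\item Every idempotent of $\HH^0(\cC_K/K)$ lies in $\HH^0(\cC/R)$.
\item Suppose that $\HH^i(\cC/R)=0$ for $i<0$ and that $\HH^0(\cC/R)=R$. If $\Phi$ is an $R$-linear autoequivalence of $\cC$ of finite order such that $\Phi_K\cong\id$, then $\Phi\cong\id$.
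\end{enumerate}
\end{theorem}

Part (1) is an analogue of the fact that the number of geometric connected components is locally constant in a smooth proper family. We deduce it from Kaledin's degeneration theorem and the Gauss--Manin connection, and we obtain (2) by applying it to an equivariant category.

\begin{con}
We work over $\CC$, and $R$ and $K$ are as in Theorem~\ref{thm:CY}. A hyperk\"ahler variety is a simply connected smooth projective variety $X$ such that $\rH^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Its dimension is $2n$ and its Picard number is $\rho(X)$. Functors are derived, and dg categories are pretriangulated and idempotent complete. We identify $\Aut\Db(X)$ with the group of isomorphism classes of invertible kernels on $X\times X$ under convolution $\circ$. For a cohomology class $\gamma$ on $X$, we write $\gamma_1,\gamma_2$ for its two pull-backs to $X\times X$.
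\end{con}

\section{Families of Calabi--Yau categories}\label{sec:CY}

We first collect the results that we need. Let $\cC$ be a smooth and proper dg category over $R$. We write $\cC=\Perf(A)$, where $A$ is a cofibrant dg algebra which is free as a graded $R$-module.

\begin{enumerate}
\item[(a)] The modules $\HH_i(\cC/R)$ are finite and free, and the Hodge-to-de Rham spectral sequence $\HH_*(\cC/R)[u^{\pm1}]\Rightarrow\HP_*(\cC/R)$ degenerates. The same holds over $K$. This is Kaledin's theorem \cite{Kal}, in the relative form of \cite[Thm.~1.3]{Mat}.

\item[(b)] The periodic cyclic homology of a dg category over $K$ carries Getzler's connection $\nabla=\nabla_{d/dt}$ \cite{Get}. It is Morita invariant and commutes with the maps induced by $K$-linear dg functors \cite[\S\S3--4]{She}. On chains it is given, in terms of a basis, by a universal formula in the structure constants and their derivatives. Using an $R$-basis of $A$, we see that $\nabla$ preserves the image of $\HP_*(\cC/R)$ in $\HP_*(\cC_K/K)$.

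\item[(c)] Suppose that $\HH^{<0}(\cC/R)=0$ and $\HH^0(\cC/R)=R$, and let $G$ be a finite group. A homomorphism from $G$ to the group of isomorphism classes of $R$-linear autoequivalences lifts to a homotopy coherent action if and only if a canonical class in $\rH^3(G,R^\times)$ vanishes. The lifts then form a torsor under $\rH^2(G,R^\times)$. The same holds over $K$. For a coherent action, the equivariant category $\cC^G$ is smooth and proper, and its formation commutes with base change \cite[\S3]{BP}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
Let the Serre functor $S$ be isomorphic to $[d]$.

(1) Put $V=\HP_d(\cC/R)$ and $V_K=\HP_d(\cC_K/K)$. By (a), these have finite filtrations $F^\bullet$ with graded pieces
\[
\mathrm{gr}^pV=\HH_{d+2p}(\cC/R),\qquad \mathrm{gr}^pV_K=\HH_{d+2p}(\cC/R)\otimes_RK,
\]
and the $\mathrm{gr}^pV$ are free. Hence $V$ is a lattice in $V_K$ and $F^pV=V\cap F^pV_K$. By (b) we have $\nabla V\subset V$. Therefore $V$ has an $R$-basis consisting of horizontal elements.

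An idempotent $e\in\HH^0(\cC_K/K)$ gives an orthogonal decomposition $\cC_K=\cC'\times\cC''$, with $e$ equal to $1$ on $\cC'$ and to $0$ on $\cC''$. The projection functor $\cC_K\to\cC'\to\cC_K$ induces an endomorphism $\pi$ of $V_K$. It preserves $F^\bullet$, acts on the graded pieces as multiplication by $e$, and commutes with $\nabla$. The matrix of $\pi$ in a horizontal basis is therefore constant, so that $\pi V\subset V$. It follows that $\pi$ preserves each $F^pV$. Thus multiplication by $e$ preserves the lattice $\HH_d(\cC/R)$ in $\HH_d(\cC_K/K)$.

As $\cC$ is smooth and proper, its Hochschild homology is computed by $\RHom(S^{-1},\id)$. Hence $\HH_d(\cC/R)$ is a free module of rank one over $\HH^0(\cC/R)$. In particular the latter ring is torsion free, and so is a subring of $\HH^0(\cC_K/K)=\HH^0(\cC/R)\otimes_RK$. Applying $e$ to a generator of this module, we find that $e\in\HH^0(\cC/R)$.

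(2) We have $\End(\Phi)=\End(\id)=R$. Thus $\Phi\cong\id$ if and only if the composition pairing $\Hom(\Phi,\id)\otimes_R\Hom(\id,\Phi)\to R$ is surjective. This can be checked after adjoining a root of $t$.

Let $\Phi^m\cong\id$, put $N=m^2$, and let $G=\ZZ/N\ZZ$. Every class in $\rH^3(\ZZ/m\ZZ,R^\times)$ is the cup product of a class of degree one with a generator of $\rH^2(\ZZ/m\ZZ,\ZZ)$. The inflation of that generator to $G$ is divisible by $m$, so the inflation map on $\rH^3$ is zero. By (c), there is a coherent action of $G$ on $\cC$ for which the generator acts as $\Phi$. Since $\Phi_K\cong\id$, the induced action on $\cC_K$ differs from the trivial action by a class in $\rH^2(G,K^\times)=K^\times/K^{\times N}$. After adjoining $t^{1/N}$, we may therefore assume that the action on $\cC_K$ is trivial.

The category $\cD=\cC^G$ is smooth and proper by (c). We claim that its Serre functor is $[d]$ (cf.~\cite[\S\S5--6]{BO} for the case of a field). Being canonical, $S$ commutes coherently with the action. As $\RHom_{\cD}(E,F)=\RHom_{\cC}(E,F)^G$ and taking invariants commutes with duality, $S$ induces the Serre functor of $\cD$. The space of morphisms $[d]\to S$ is discrete, because $\HH^{<0}(\cC/R)=0$, and is a free $R$-module of rank one. The group $G$ acts trivially on this module, since it does so after tensoring with $K$. Hence an isomorphism $[d]\to S$ is $G$-equivariant, which proves the claim.

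Every object of $\cD_K$ is the direct sum of its isotypic components for $G$. Let $e\in\HH^0(\cD_K/K)$ be the projector onto the invariant component. By (1), it is an endomorphism of $\id_{\cD}$. Composing with the induction functor $\cC\to\cD$ and the forgetful functor $\cD\to\cC$, we obtain an endomorphism of $\bigoplus_{i=0}^{N-1}\Phi^i$. Over $K$ this functor is $K[G]\otimes\id$, and the endomorphism is the matrix all of whose entries are $1/N$. Two of its entries are morphisms $\varphi\colon\id\to\Phi$ and $\psi\colon\Phi\to\id$, defined over $R$, with $\psi\varphi=N^{-2}$. Thus $\Phi\cong\id$.
\end{proof}

\begin{remark}
The assumption that $\Phi$ has finite order is essential. Take a family of K3 surfaces whose special fibre contains a $(-2)$-curve $C$ which does not deform to first order. The spherical twist along $\OO_C$ on the total space is the identity on the generic fibre, but it restricts to the square of a spherical twist on the special fibre \cite{HTh}.
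\end{remark}

\section{Twisted deformations}\label{sec:def}

Throughout this section $X$ is a hyperk\"ahler variety. By the Hochschild--Kostant--Rosenberg theorem, the groups $\HH^i(X)=\Ext^i(\OO_\Delta,\OO_\Delta)$ satisfy
\begin{equation}\label{eqn:HH}
\HH^{<0}(X)=0,\qquad \HH^0(X)=\CC,\qquad \HH^1(X)=0,
\end{equation}
and $\HH^2(X)=\rH^2(\OO_X)\oplus \rH^1(T_X)\oplus \rH^0(\wedge^2T_X)$. The form $\sigma$ identifies this last space with $\rH^2(X,\CC)$. In particular $\Aut_0(X)$ acts trivially on $\HH^2(X)$.

\subsection{Lifting kernels}\label{sec:lift}
The universal formal deformation $X_B$ of $X$ is defined over a power series ring $B$ with tangent space $\rH^1(T_X)$. Fix a finite affine open cover of $X$ which trivialises a basis of the lattice $\Pic X$. As $\rH^i(\OO_X)=0$ for odd $i$, the $B$-module $\rH^2(X_B,\OO)$ is free of rank one, and its formation commutes with tensoring with finite $B$-modules. Choose a \v Cech cocycle $\beta_0$ representing a generator, and put
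\[
\Lambda=B[[s]],\qquad \alpha=\exp(s\beta_0).
\]
Then $\alpha$ defines a $\mathbb G_m$-gerbe on $X_\Lambda$ which is trivialised on $X$. The tangent space of $\Spf\Lambda$ is $W=\rH^1(T_X)\oplus\rH^2(\OO_X)$.

Let $\Lambda\to A$ be a local homomorphism, where $A$ is a complete noetherian local ring with residue field $\CC$. If $A$ is artinian, we let $\cK(A)$ be the dg category of $(\alpha^{-1}\boxtimes\alpha)$-twisted perfect complexes on $X_A\times_AX_A$. In general we let $\cK(A)$ be the limit of the categories $\cK(A/\mathfrak m_A^j)$. We define $\Perf(X_A,\alpha)$ in the same way. The category $\cK(A)$ is monoidal under convolution, with unit $\OO_\Delta$, and it acts $A$-linearly on $\Perf(X_A,\alpha)$. We write $Q_0\in\Db(X\times X)$ for the restriction of $Q\in\cK(A)$ to the closed fibre.

The complex $\RHom(Q,Q')$ is perfect over $A$ and commutes with base change. Its minimal model has rank $\dim\Ext^i(Q_0,Q'_0)$ in degree $i$. If $Q_0$ is invertible, then $\Ext^i(Q_0,Q_0)=\HH^i(X)$. In this case \eqref{eqn:HH} shows that $\End(Q)=A$, and that the minimal model of $\RHom(Q,Q)$ is zero in degree $1$ and in negative degrees.

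\begin{lemma}\label{lem:lift}
Let $P\in\Db(X\times X)$ be an invertible kernel. For every $A$, it has at most one lift to $\cK(A)$ up to isomorphism. If $P$ acts trivially on $\HH^2(X)$ and some positive power of $P$ is a shift of $\OO_\Delta$, then $P$ lifts to an invertible object $P_\Lambda$ of $\cK(\Lambda)$.
\end{lemma}

\begin{proof}
Let $A'\to A$ be a surjection of artinian $\Lambda$-algebras with kernel $\CC$, and let $Q\in\cK(A)$. There is an obstruction $o(Q)\in\Ext^2(Q_0,Q_0)$ to lifting $Q$ to $A'$. If it vanishes, then $\Ext^1(Q_0,Q_0)$ acts transitively on the isomorphism classes of lifts of $Q$. Moreover
\begin{equation}\label{eqn:Leibniz}
o(Q\circ Q')=o(Q)\circ\id_{Q'_0}+\id_{Q_0}\circ\, o(Q').
\end{equation}
To see this, write $A'$ as a homotopy fibre product $A\times_{\CC\oplus\CC[1]}\CC$. Applying \cite[\S16.2]{Lur} on affine open subsets and gluing, we obtain a monoidal equivalence
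\[
\cK(A')\simeq\cK(A)\times_{\cK(\CC\oplus\CC[1])}\cK(\CC).
\]
The lifts of $Q_0$ to $\cK(\CC\oplus\CC[1])$ are classified by $\Ext^2(Q_0,Q_0)$ and have automorphism group $\Ext^1(Q_0,Q_0)$. The class $o(Q)$ is that of the image of $Q$, and \eqref{eqn:Leibniz} expresses the bilinearity of convolution.

Uniqueness now follows from $\HH^1(X)=0$ by induction. For existence, suppose that $Q\in\cK(A)$ lifts $P$, and that $P^{\circ m}\cong\OO_\Delta[j]$. By uniqueness $Q^{\circ m}\cong\OO_\Delta[j]$, which is unobstructed. Write $o(Q)=\omega\circ\id_P$ with $\omega\in\HH^2(X)$. Then \eqref{eqn:Leibniz} gives
\[
0=\omega+P\cdot\omega+\dots+P^{m-1}\cdot\omega=m\omega,
\]
so $Q$ lifts to $A'$. By induction we obtain $P_\Lambda$. It is invertible because $P_\Lambda^{\circ m}\cong\OO_\Delta[j]$.
\end{proof}

For $P$ as in the second part of the lemma, we write $P_A$ for its lift to $A$. By uniqueness, these lifts are compatible with convolution. The lemma applies in particular to the structure sheaf of the graph of an element $f\in\Aut_0(X)$, and we denote the resulting lift by $\OO_f$.

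\subsection{Sheaves on a very general deformation}
Let $(\eta,\beta)\in W$. For $Y=X$ put $(\eta_Y,\beta_Y)=(\eta,\beta)$, and for $Y=X\times X$ put $(\eta_Y,\beta_Y)=(\eta_1+\eta_2,\beta_2-\beta_1)$. These classes describe the induced twisted first order deformation of $Y$.

Let $F$ be a coherent sheaf on $Y$, with Atiyah class $\At(F)$. The obstruction to extending $F$ to a flat twisted sheaf on this deformation is $\eta_Y\ctr\At(F)\pm\beta_Y\cdot\id_F$. The first term is the usual obstruction, and the second is the change in the cocycle condition; see \cite{BF,Tod}. Suppose that it vanishes. Multiplying by $\At(F)^k$ and taking traces, as in \cite[\S4]{BF}, we obtain
\begin{equation}\label{eqn:semireg}
\eta_Y\ctr\ch_{k+1}(F)+c_k\,\beta_Y\wedge\ch_k(F)=0\quad\text{in }\rH^{k+2}(Y,\Omega^k_Y)
\end{equation}
for all $k\geq0$, where the $c_k$ are non-zero universal constants.

For fixed $F$ and $k$, equation \eqref{eqn:semireg} defines a linear subspace of $W$. As Chern characters are rational classes, only countably many subspaces arise in this way. Call $(\eta,\beta)$ \emph{very general} if it lies in none of them other than $W$ itself. For the rest of this section, we fix a local homomorphism $\Lambda\to R$ whose tangent vector is very general. We write $\fX$ for the resulting formal scheme over $R$.

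\begin{lemma}\label{lem:sheaves}
Let $\cF$ be a non-zero $R$-flat twisted coherent sheaf on $\fX$ or on $\fX\times_R\fX$, and let $F=\cF/t\cF$. Let $z$ be the effective cycle formed by the components of $F$ of maximal dimension, taken with their multiplicities.
\begin{enumerate}
\item On $\fX$, the sheaf $F$ has finite support.
\item On $\fX\times_R\fX$, we have $(\gamma_2-\gamma_1)\wedge[z]=0$ for all $\gamma\in\rH^2(X,\CC)$, and $(\eta_1+\eta_2)\ctr\ch(F)=0$ for all $\eta\in\rH^1(T_X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By our choice of tangent vector, \eqref{eqn:semireg} holds for all $(\eta,\beta)\in W$. Thus its two terms vanish separately, which gives the last assertion. The class $[z]$ is the leading term of $\ch(F)$.

In case (1) we find that $\bar\sigma\wedge[z]=0$, and so $\sigma\wedge[z]=0$ by complex conjugation. Contraction with $\eta$ is a derivation which kills $[z]$. Hence $(\eta\ctr\sigma)\wedge[z]=0$ for all $\eta$. The classes $\eta\ctr\sigma$ exhaust $\rH^{1,1}(X)$, so $[z]$ is killed by all of $\rH^2(X,\CC)$. In particular it is killed by an ample class, and therefore $\dim z=0$. In case (2) the same argument applies to $\sigma_2-\sigma_1$ and $\eta_1+\eta_2$.
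\end{proof}

\subsection{Kernels on a very general deformation}
On an affine open subset $\Spf C$ of $\fX$ or $\fX\times_R\fX$ over which the gerbe is trivial, our complexes are perfect complexes over the regular ring $C$. They therefore have coherent twisted cohomology sheaves and can be truncated.

We call two objects \emph{isogenous} if they become isomorphic once all morphism groups are tensored with $K$. The restrictions of isogenous objects to the closed fibre have the same class in $K$-theory. Indeed, the cone of an isogeny is built from sheaves killed by $t$, and the derived restriction of such a sheaf has class zero.

\begin{proposition}\label{prop:generic}
Let $Q\in\cK(R)$ be invertible. There are unique $f\in\Aut_0(X)$ and $m\in\ZZ$ such that $Q$ is isogenous to $\OO_f[m]$.
\end{proposition}

\begin{proof}
The objects $\OO_f$ are $R$-flat sheaves. A non-zero morphism $\OO_f\to\OO_{f'}$, divided by a suitable power of $t$, remains non-zero on the closed fibre, and this forces $f=f'$. This proves uniqueness. For existence, let $\fX_K$ be the rigid generic fibre of $\fX$. It is smooth, proper and connected, of dimension $2n$.

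\emph{Step 1: images of points.}
Let $x\in\fX_K$. Its closure in $\fX$ is finite over $R$ and local, so its structure sheaf $\OO_x$ may be viewed as a twisted sheaf. Let $E$ be the image of $\OO_x$ under $Q$. As $Q$ acts by an equivalence, we have
\[
\Ext^{<0}(E,E)\otimes K=0,\qquad \End(E)\otimes K\cong k(x).
\]
We now work up to isogeny and follow a standard argument \cite[Lem.~4.5]{HuyFM}. By Lemma~\ref{lem:sheaves}(1), the cohomology sheaves of $E$ are of finite length on $\fX_K$. The $\Ext$ groups between such sheaves supported at distinct points of $\fX_K$ are killed by a power of $t$. Since $E$ is indecomposable, it is supported at a single point $y\in\fX_K$.

Let $\mathcal H^a$ and $\mathcal H^b$ be the lowest and the highest cohomology sheaves of $E$. There is a non-zero composition $\mathcal H^b\to\OO_y\to\mathcal H^a$. It induces a non-zero morphism $E\to E[a-b]$, so that $a=b$. This morphism is then invertible, as $k(x)$ is a field. Hence $E$ is isogenous to a shift of $\OO_y$, and $k(y)\cong k(x)$ over $K$.

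\emph{Step 2: the generic fibre of $Q$.}
By Step 1, the derived restriction of $Q_K$ to $\{x\}\times\fX_K$ has total cohomology of dimension one over $k(x)$, for every $x$. By the local criterion for flatness \cite[Lem.~3.31]{HuyFM}, at each point of its support $Q_K$ is a shift of a sheaf which is flat over the first factor. Moreover, each fibre $\{x\}\times\fX_K$ meets the support of exactly one cohomology sheaf of $Q_K$, and it does so in a single point.

By the proper mapping theorem, the images of these supports partition $\fX_K$ into finitely many closed analytic subsets. As $\fX_K$ is connected, $Q_K$ has only one cohomology sheaf, say in degree $-m$. Let $Z$ be the closed subspace defined by its annihilator. Then $Z$ is proper and quasi-finite, hence finite, over the first factor. Locally on $\fX_K$ our sheaf is free of rank one over $\OO_{\fX_K}$, and $\OO_Z$ acts faithfully on it. Hence $Z\to\fX_K$ is an isomorphism and the sheaf is invertible on $Z$.

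Let $\cF$ be the quotient of $\mathcal H^{-m}(Q)$ by its $t$-power torsion, so that $Q$ is isogenous to $\cF[m]$. Its annihilator defines an $R$-flat closed formal subscheme $\fZ\subset\fX\times_R\fX$ with generic fibre $Z$. The closed fibre of $\fZ$ is thus of pure dimension $2n$, and it is the support of $F=\cF/t\cF$.

\emph{Step 3: the closed fibre.}
Let $z$ be the cycle of $F$. If $x$ is $K$-rational in Step 1, then so is $y$. Since $\ch(Q_0)=(-1)^m\ch(F)$, restricting to the closed fibre shows that $z$ has degree one over the first factor. So exactly one component $Z_1$ of $z$ dominates the first factor. It occurs with multiplicity one and maps birationally.

Let $h$ be an ample class on $X$ and put $\tau=\sigma_2-\sigma_1$. Lemma~\ref{lem:sheaves}(2) gives
\begin{equation}\label{eqn:degrees}
\int_z h_1^ah_2^{2n-a}=\int_Xh^{2n}\quad(0\leq a\leq 2n),\qquad
\int_z\tau\bar\tau(h_1+h_2)^{2n-2}=0.
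\end{equation}
Each component of $z$ contributes non-negatively to the last integral, and contributes zero only if $\tau$ vanishes on its smooth locus. Thus $\sigma_2^n=\sigma_1^n\neq0$ on $Z_1$, so $Z_1$ also dominates the second factor. It follows that both $\int_{Z_1}h_1^{2n}$ and $\int_{Z_1}h_2^{2n}$ are at least $\int_Xh^{2n}$. By the Khovanskii--Teissier inequalities \cite[Thm.~1.6.1]{Laz}, the same lower bound holds for all $\int_{Z_1}h_1^ah_2^{2n-a}$. Comparing with \eqref{eqn:degrees}, we get
\[
\int_{z-Z_1}(h_1+h_2)^{2n}\leq0,
\]
whence $z=Z_1$.

By \eqref{eqn:degrees}, the variety $Z_1$ has degree one over both factors, so it is the graph of a birational self-map $f$ of $X$. Pushing forward the relation $\gamma_2\wedge[z]=\gamma_1\wedge[z]$ to the first factor, we see that $f$ acts trivially on $\rH^2(X,\CC)$. Now $f$ is an isomorphism in codimension one, as $\omega_X$ is trivial, and it preserves an ample class. It is therefore an automorphism, and $f\in\Aut_0(X)$.

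\emph{Step 4: conclusion.}
By Step 3, the first projection $\fZ\to\fX$ is finite. It is an isomorphism on generic fibres, $\fZ$ is $R$-flat and $\fX$ is normal. Hence it is an isomorphism. As $\fZ$ is now regular, the double dual $\cF'$ of $\cF$ on $\fZ$ is an invertible twisted sheaf, and it is isogenous to $\cF$. Its reduction $F'$ is a line bundle $L$ on the graph of $f$, which we identify with $X$.

We have $\ch_{2n}(F')=[z]$ and $\ch_{2n+1}(F')=c_1(L)_1\wedge[z]$. Applying Lemma~\ref{lem:sheaves}(2) to $\cF'$ and pushing forward to the first factor, we find that $\eta\ctr c_1(L)=0$ for all $\eta$. The pairing
\begin{equation}\label{eqn:pairing}
\rH^1(T_X)\times\rH^1(\Omega^1_X)\to\rH^2(\OO_X)
\end{equation}
is perfect: via $\sigma$, it is a non-zero multiple of the Beauville--Bogomolov form on $\rH^{1,1}(X)$. Hence $L$ is trivial. Thus $\cF'$ lifts the structure sheaf of the graph of $f$, and $\cF'\cong\OO_f$ by Lemma~\ref{lem:lift}.
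\end{proof}

\section{Finite groups of autoequivalences}\label{sec:main}

The deformation in Proposition~\ref{prop:generic} is not algebraic, so Theorem~\ref{thm:CY} does not apply to it. We now show that algebraic deformations are dense enough for us to pass from one to the other.

\begin{lemma}\label{lem:algebraic}
Let $X$ be a hyperk\"ahler variety with $\rho(X)\geq2$, and let $0\neq\theta\in\Lambda$. There is a local homomorphism $\Lambda\to R$ which does not kill $\theta$ and for which $\cK(R)$ is the category of $R$-linear endofunctors of a dg category $\cC$ satisfying the hypotheses of Theorem~\ref{thm:CY}(2).
\end{lemma}

\begin{proof}
Given $L\in\Pic X$, lift its transition functions to a cochain $g$ of units on $X_B$. The logarithm of the coboundary $\delta g$ has a class in $\rH^2(X_B,\mathfrak m_B\OO)$, which we write as $\ell_L\beta_0$ with $\ell_L\in\mathfrak m_B$. The function $\ell_L$ is additive in $L$. Up to a constant, its linear term is $\eta\mapsto\eta\ctr c_1(L)$. Let $L_1,\dots,L_\rho$ be a basis of $\Pic X$. As \eqref{eqn:pairing} is perfect, we can complete the $\ell_{L_i}$ by functions $y_j$ to a system of coordinates on $B$.

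Consider the homomorphisms $\Lambda\to R$ given by
\[
\ell_{L_i}\mapsto\lambda(L_i)t,\qquad y_j\mapsto\mu_jt,\qquad s\mapsto\nu t,
\]
where $\lambda\in\Hom(\Pic X,\QQ)$ and $\mu_j,\nu\in\QQ$. They send $\ell_L$ to $\lambda(L)t$ for every $L$. Since $\rho(X)\geq2$, the condition that $\lambda$ take both signs on the ample cone is non-empty, and it is open in the real topology. The parameters satisfying it are therefore Zariski dense. We choose such parameters at which the initial form of $\theta$ does not vanish, so that $\theta$ is not killed. There are then an ample line bundle $H$, a line bundle $L$ and an integer $k\geq1$ such that
\[
\lambda(H)=0,\qquad \lambda(L)=k\nu.
\]

The first equation says that $H$ lifts to the formal scheme $X_R$. Hence $X_R$ is the completion of a smooth projective $R$-scheme $\mathcal X$. The second says that the cocycle $\alpha^k=\exp(\lambda(L)t\beta_0)$ is cohomologous to $\delta g$, so it is the coboundary of a cochain of units on $X_R$. By the Kummer sequence, the gerbes $\alpha$ on the thickenings $X_{R/t^j}$ are induced by a compatible system of $\mu_k$-gerbes. By proper base change and the topological invariance of the \'etale site, this system comes from a $\mu_k$-gerbe on $\mathcal X$. Thus $\alpha$ is the completion of a torsion $\mathbb G_m$-gerbe on $\mathcal X$. By Gabber's theorem \cite{dJ}, the latter is represented by an Azumaya algebra $\mathcal A$.

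The category $\cC=\Perf(\mathcal X,\mathcal A)$ is smooth and proper over $R$, and its $R$-linear endofunctors are the perfect $\mathcal A^{\mathrm{op}}\boxtimes\mathcal A$-modules on $\mathcal X\times_R\mathcal X$ (see \cite{Toe}). Completion identifies these with $\cK(R)$. Indeed, it is fully faithful by the theorem on formal functions. As $\mathcal X\times_R\mathcal X$ is regular, it is essentially surjective by Grothendieck's existence theorem applied to the cohomology sheaves. The Serre functor of $\cC$ is $[2n]$, since $\omega_{\mathcal X/R}$ is trivial. Finally $\HH^*(\cC/R)$ is computed by $\RHom(\OO_\Delta,\OO_\Delta)$, so the remaining hypotheses were checked in \S\ref{sec:lift}.
\end{proof}

We also use the following standard fact on base change.
\begin{enumerate}
\item[$(*)$] Let $A\to F$ be a homomorphism from a noetherian ring to a field, and let $M$ be a perfect complex over $A$ with $\rH^1(M\otimes_AF)=0$. Then the map $\rH^0(M)\otimes_AF\to\rH^0(M\otimes_AF)$ is surjective.
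\end{enumerate}
To see this, localise at the kernel of $A\to F$ and note that the minimal model of $M$ is zero in degree $1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\rho(X)\geq2$. By Lemma~\ref{lem:lift}, every $P\in G$ lifts to $P_\Lambda\in\cK(\Lambda)$. Choose a homomorphism $\Lambda\to R$ with very general tangent vector. By Proposition~\ref{prop:generic}, the object $P_R$ is isogenous to $\OO_{r(P)}[m(P)]$ for unique $r(P)\in\Aut_0(X)$ and $m(P)\in\ZZ$. Lifts and isogenies are compatible with convolution, so $r$ and $m$ are homomorphisms. As $G$ is finite, we have $m=0$. Hence $P$ has the same class in $K$-theory as the structure sheaf of the graph of $r(P)$, and so it acts on cohomology as $r(P)_*$.

It remains to show that $r$ is injective. Let $r(P)=1$. After base change along $\Lambda\to R\to K$, both $\RHom(\OO_\Delta,P_\Lambda)$ and $\RHom(P_\Lambda,\OO_\Delta)$ become isomorphic to $\RHom(\OO_\Delta,\OO_\Delta)\otimes K$. This complex has $\rH^0=K$ and $\rH^1=0$. By $(*)$, there are morphisms
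\[
\varphi\colon\OO_\Delta\to P_\Lambda,\qquad \psi\colon P_\Lambda\to\OO_\Delta
\]
which become isomorphisms over $K$. In particular $\theta=\psi\varphi\in\Lambda$ is non-zero.

Now replace $\Lambda\to R$ by the homomorphism which Lemma~\ref{lem:algebraic} attaches to $\theta$. Then $P_R$ is an autoequivalence $\Phi$ of $\cC$ of finite order. As $\theta$ is invertible in $K$, the identity is a direct summand of $\Phi_K$. Since $\End(\Phi_K)=K$, we get $\Phi_K\cong\id$. Theorem~\ref{thm:CY} shows that $P_R\cong\OO_\Delta$. Restricting to the closed fibre, we conclude that $P\cong\OO_\Delta$.

Suppose now that $\rho(X)=1$. The polarised deformation space of $X$ is smooth of dimension $b_2(X)-3\geq1$. So there is a smooth projective family $\mathcal X\to T$ over a smooth connected affine curve, with fibre $X$ and non-zero Kodaira--Spencer class at a point $0\in T$. Identify $\widehat\OO_{T,0}$ with $R$ and take $s=0$. By Lemma~\ref{lem:lift} and the existence theorem, the elements $P\in G$ lift to kernels $P_R$ on the scheme $\mathcal X_R\times_R\mathcal X_R$, compatibly with convolution. These kernels, together with the finitely many isomorphisms which express the group law, descend to a finitely generated $\OO(T)$-subalgebra $A\subset R$. The scheme $\Spec A$ is integral and dominates $T$. It has a closed point, given by $A\to R\to\CC$, at which we recover $X$ and $G$.

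In a non-trivial one-parameter family of hyperk\"ahler manifolds, the points where the Picard number jumps are dense \cite[Thm.~1.1]{Og03}. Hence there is a closed point $p\in\Spec A$ whose fibre $X_p$ has $\rho(X_p)\geq2$. The homomorphism $G\to\Aut\Db(X_p)$ is injective. Indeed, suppose that $P_p\cong\OO_\Delta$. Then $(*)$ gives morphisms $\varphi,\psi$ as above over $A$, with $\psi\varphi$ non-zero in $A$ and hence in $R$. Theorem~\ref{thm:CY}, applied to $\Perf(\mathcal X_R)$, shows that $P\cong\OO_\Delta$.

The spaces $\HH^2$ of the fibres form a vector bundle on $\Spec A$ on which $G$ acts, and the character of this action is constant. So $G$ acts trivially on $\HH^2(X_p)$. By the first case, we obtain an injection $G\to\Aut_0(X_p)$ which is compatible with the actions on cohomology. The groups $\Aut_0$ of the fibres form a local system acting on the family \cite[Thm.~2.1]{HT}, and the cohomology classes of our kernels are locally constant. Parallel transport along a path in $(\Spec A)(\CC)$ thus yields the required injection $G\to\Aut_0(X)$.
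\end{proof}

\begin{remark}
The assumption $b_2(X)\geq4$ was used only to reach Picard number $2$. Our proof does not cover the case $b_2(X)=3$, of which no example is known.
\end{remark}

\section{Level structure}\label{sec:level}

We pass from rational cohomology to finite level by means of Minkowski's lemma: for $N\geq3$, an element of finite order of $\GL(\LL)$ which is trivial modulo $N$ is trivial (cf.~\cite[Cor.~2.2]{JL} for the same step in the case of automorphisms of hypersurfaces).

\begin{proof}[Proof of Theorem \ref{thm:level}]
We first note that an autoequivalence which acts trivially on $\rH^*(X,\QQ)$ also acts trivially on $\HH^2(X)$. Indeed, it acts trivially on $\HH_*(X)$ by \cite[Thm.~1.2]{MS}. This action is compatible with the $\HH^*(X)$-module structure, and $\HH_*(X)$ is free of rank one over $\HH^*(X)$ because $\omega_X$ is trivial.

(1) Let $G$ be a finite subgroup. By Minkowski's lemma, $G\cap\Gamma_X(3)$ acts trivially on $\rH^*(X,\QQ)$. It therefore embeds into $\Aut_0(X)$ by Theorem~\ref{thm:main}. The quotient of $G$ by this subgroup embeds into $\GL(\LL/3\LL)$.

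(2) Let $\Phi\in\Gamma_X(N)$ have finite order. As before it acts trivially on $\rH^*(X,\QQ)$. By Theorem~\ref{thm:main}, there is an automorphism of $X$ of the same order which acts trivially on $\rH^*(X,\QQ)$. Our assumption gives $\Phi\cong\id$.

Suppose next that $\Phi\in\Gamma_X(N)$ satisfies $\Phi^k\cong[2j]$ with $k\geq1$. Again $\Phi$ acts trivially on $\rH^*(X,\QQ)$. By Lemma~\ref{lem:lift} and Proposition~\ref{prop:generic}, its kernel lifts to a very general deformation, where it is isogenous to some $\OO_f[m]$. Then $km=2j$. Moreover $m$ is even, as $(-1)^mf_*$ is the identity on cohomology. Hence $\Phi[-m]$ is an element of finite order of $\Gamma_X(N)$, and so $\Phi\cong[m]$.
\end{proof}

\begin{corollary}\label{cor:known}
Let $X$ be a projective hyperk\"ahler variety which is a K3 surface, or is of $\mathrm{K3}^{[n]}$, generalised Kummer, $\mathrm{OG6}$ or $\mathrm{OG10}$ type, or is a fourfold with $b_2(X)\geq4$. Then the kernel of $\Aut\Db(X)\to\GL(\rH^*(X,\QQ))$ is torsion free, and $\Aut\Db(X)$ is virtually torsion free. For K3 surfaces and in types $\mathrm{K3}^{[n]}$ and $\mathrm{OG10}$, every finite group of autoequivalences acts faithfully on $\HH^2(X)$.
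\end{corollary}

\begin{proof}
The group $\Aut_0(X)$ is trivial for K3 surfaces and in types $\mathrm{K3}^{[n]}$ and $\mathrm{OG10}$ \cite{Bea,HT,MW}. It acts faithfully on $\rH^*(X,\QQ)$ in generalised Kummer type \cite{Og20} and in dimension four \cite{JiL}. The same holds in type $\mathrm{OG6}$, by the description of the fixed loci in \cite{MW} and the Lefschetz fixed point formula. The result now follows from Theorems~\ref{thm:main} and~\ref{thm:level}.
\end{proof}

\end{document}
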